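\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\J{\mathcal J}
\def\V{\mathcal V}
\def\ga{\gamma}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\th{\theta}
\def\Th{\Theta}
\def\bth{\bar\theta}
\def\bTh{\bar\Theta}
\def\db{\bar\partial}
\def\Re{\operatorname{Re}}
\def\<{\langle}
\def\>{\rangle}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\begin{document}

\title{Rank rigidity in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a four-dimensional Hadamard manifold of higher rank is a Riemannian product. No isometries are required.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
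A {\em Hadamard manifold} is a smooth, complete, simply connected Riemannian manifold of non-positive sectional curvature. It has {\em higher rank} if every geodesic carries a non-zero parallel Jacobi field orthogonal to it. By the theorem of Ballmann and Burns--Spatzier, such a manifold is a product or a symmetric space, provided that it has bounded curvature and a quotient of finite volume \cite{Ba,BuSp}. Eberlein and Heber weakened these assumptions to the duality condition \cite{EH}. All of these proofs depend on recurrent geodesics.

It is a long-standing question whether completeness alone suffices; see the introduction of \cite{BeSa}. Heber gave a positive answer for homogeneous manifolds \cite{He}, and Bettiol and Schmidt gave one in dimension three, even without a sign condition on the curvature \cite{BeSc}. We settle the question in dimension four.

\begin{introthm}\label{thm_A}
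Every four-dimensional Hadamard manifold of higher rank splits as a non-trivial Riemannian product.
\end{introthm}

We assume neither analyticity nor a lower curvature bound. Symmetric spaces do not appear in the conclusion because the irreducible ones of higher rank have dimension at least five. The statement is not local. The punctured Euclidean cone over a $3$-manifold of curvature at most $1$ has non-positive curvature and higher rank, and in general it does not split locally. Our proof uses the dimension throughout, and we make no claim about higher dimensions.

\subsection{Applications at infinity}
Following \cite{St}, call a subset of the ideal boundary {\em symmetric} if it contains one endpoint of a geodesic line only if it contains the other. Eberlein showed that a non-empty proper closed symmetric set forces non-transitive holonomy \cite{Eb}, and Stadler proved the corresponding rigidity theorem for cocompact singular spaces \cite{St}. To apply either result one has to find such a set, and this is usually done with a group. In dimension four the Tits diameter is enough.

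\begin{introthm}\label{thm_B}
For a four-dimensional Hadamard manifold $M$ the following are equivalent.
\begin{enumerate}
\item $M$ has higher rank.
\item The Tits boundary of $M$ has diameter $\pi$.
\item The ideal boundary contains a non-empty proper closed symmetric set.
\item $M$ is a non-trivial product.
\end{enumerate}
\end{introthm}

In particular, the Diameter Rigidity Conjecture of Ballmann and Buyalo \cite{BaBu} holds for $4$-manifolds, even without its assumption on the limit set. For singular spaces that assumption cannot be omitted \cite{BB}.

\subsection{On the proof of Theorem~\ref{thm_A}}
The plan resembles the dichotomy at the heart of \cite{St}. There, a point on the ideal sphere of a flat is either regular or singular. In the singular case, recentering by isometries produces additional flat pieces, and these force symmetry. We have no isometries, and no theorem of \cite{St} enters our proof. Our dichotomy concerns the ideal circles of all flats through a single point $p$.

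Suppose that the curvature at $p$ singles out a unique flat through a generic direction. If the resulting circles meet, then their intersection points are singular and have large parallel sets. We show that $M$ then splits. Otherwise the circles fiber the sphere at infinity, and the flats are tangent to the complex lines of an almost complex structure. We exclude this regular case by a computation with moving frames. It exhibits a geodesic along which a curvature quantity satisfies $\dot a>a^2$, and this contradicts completeness.

There remain the points at which the curvature is the square of a single $2$-form. A second Riccati inequality shows that this form is decomposable. We then obtain a family of disjoint flats whose ideal circles meet pairwise, and we prove that they have a common point. This last step is related to the open book decompositions of \cite{BeSc}.

\subsection{Organization}
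Section~\ref{sec_pre} fixes notation. Section~\ref{sec_flats} constructs complete flats without recurrence. Section~\ref{sec_sing} sets up the dichotomy and treats its singular side, and Section~\ref{sec_ell} treats the regular side. Section~\ref{sec_deg} deals with the remaining points. The theorems are proved in Section~\ref{sec_main}.

\section{Preliminaries}\label{sec_pre}

General references are \cite{BaBook,BGS}. From now on $M$ is a four-dimensional Hadamard manifold with metric $g=\<\cdot,\cdot\>$, and $\ga_v$ is the geodesic with initial vector $v$.

\subsection{Curvature}
We use $R(x,y)=[\nabla_x,\nabla_y]-\nabla_{[x,y]}$ and set
\[K(v,w):=\<R(v,w)v,w\>\geq 0.\]
A plane is {\em null} if $K$ vanishes on it. Since $K\geq0$, the equation $K(v,w)=0$ holds if and only if $w$ lies in the kernel of the Jacobi operator $R(\cdot,v)v$. We need the following special feature of dimension four.

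\begin{thm}[\cite{Th}]\label{thm_thorpe}
For every $p\in M$ there are linearly independent $2$-forms $\ph_1,\ldots,\ph_r$ on $T_pM$, with $r\geq0$, such that $K(v,w)=\sum_i\ph_i(v,w)^2$.
\end{thm}

We fix such forms and denote their span by $\Phi_p$. A plane is null precisely if all of $\Phi_p$ vanishes on it.

The {\em nullity} at $p$ is $N_p=\{v\mid R(v,\cdot)=0\}$. On the open set where $N_p$ has minimal dimension, it is tangent to a foliation with complete, flat, totally geodesic leaves \cite{Ma}.

\subsection{Parallel sets}
For a complete totally geodesic submanifold $S$, the {\em parallel set} $P(S)$ is the union of all submanifolds parallel to $S$. It is closed and convex, and it splits as $S\times Y$ \cite[Section~2.3]{KL}. If $\ell_1,\ldots,\ell_k$ are lines whose directions span a flat $F$, then
\begin{equation}\label{eq_par}
P(F)=P(\ell_1)\cap\ldots\cap P(\ell_k).
\end{equation}
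This follows by induction: a line through a point of $P(\ell_1)=\R\times Y$ which is parallel to $\ell_2$ stays in $P(\ell_1)$, and it projects to a parallel of the projection of $\ell_2$.

\subsection{Rank}
Let $\J(v)$ be the space of initial values of parallel Jacobi fields along $\ga_v$. Its dimension is the {\em rank} of $v$, an upper semicontinuous function. The tangent cone of $P(\ga_v)$ at the footpoint of $v$ lies in $\J(v)$. The norm of a Jacobi field is convex, and bounded Jacobi fields are parallel.

\section{Flats without recurrence}\label{sec_flats}

The first lemma goes back to \cite{BBE}. We include the argument because we need it for ranks which are not minimal.

\begin{lem}\label{lem_int}
Suppose that the rank is constant near the unit vector $v\in T_pM$. Then $\J$ is smooth near $v$, and $P(\ga_v)$ contains a neighborhood of $p$ in $\exp_p\J(v)$.
\end{lem}

\begin{proof}
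For large $T$, the space $\J(v)$ is the kernel of the non-negative form $w\mapsto\int_{-T}^TK(\dot\ga_v,w(t))\,dt$, where $w(t)$ is parallel. By semicontinuity the same $T$ works for all nearby vectors. Hence $\J$ is smooth.

Let $v_s$ be an integral curve, starting at $v$, of the horizontal lift of a smooth section of $\J$. The variation $\ga_{v_s}$ has parallel Jacobi fields, so each $\ga_{v_s}$ stays at bounded distance from $\ga_v$. Therefore the tangent cone of the convex set $P(\ga_v)$ at $p$ is all of $\J(v)$.
\end{proof}

\begin{prop}\label{prop_flat}
If $M$ has higher rank, then every geodesic of rank $2$ lies in a $2$-flat.
\end{prop}

\begin{proof}
The vectors of rank $2$ form an open set. Let $v$ be one of them, with footpoint $p$. By Lemma~\ref{lem_int}, $P(\ga_v)$ is a flat strip with $\ga_v$ in its interior. If $w$ is close to $v$ and tangent to the strip, then $\ga_w$ stays in the strip on $[-T,T]$. Hence $\J(w)$ is the tangent plane of the strip.

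Near $p$, the surfaces $\exp\J(w)$ with $w$ close to $v$ thus form a smooth family of totally geodesic surfaces. The surface does not change while $w$ moves in its three-dimensional unit tangent bundle. Differentiating the family at $v$ therefore gives a space $\V$ of normal vector fields on the strip near $p$, of dimension at most $7-3=4$. These fields solve the Jacobi equation along every segment.

Every Jacobi field along $\ga_v$ normal to the strip comes from a variation of $v$. So restriction to $\ga_v$ identifies $\V$ with the four-dimensional space of such fields. Moreover, $\V$ does not change if we replace $v$ by a nearby vector tangent to the strip.

Denote by $\ga_h$ the parallel of $\ga_0=\ga_v$ at signed distance $h$. Let $h_1>0$ be maximal such that $\ga_h$ exists and has rank $2$ for $0\leq h<h_1$, and suppose $h_1<\infty$. By the preceding paragraph, $\V$ continues to a four-dimensional space of fields on a strip $\R\times(-\eps,h_1)$. The line $\ga_{h_1}$ exists because $P(\ga_v)$ is closed. Solving the Jacobi equation along transversal segments extends every $J\in\V$ smoothly to this line. The function $|J|$ is convex on $\R\times(-\eps,h_1]$.

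If $J$ is bounded on $\ga_{h_1}$, then by convexity it is bounded on $\ga_0$. It is then parallel along $\ga_0$, and so $J=0$. Consequently, restriction to $\ga_{h_1}$ maps $\V$ injectively, hence onto the Jacobi fields normal to the strip, and none of these is parallel and non-zero. Thus $\ga_{h_1}$ has rank $2$. By Lemma~\ref{lem_int}, this contradicts the maximality of $h_1$. The same argument applies to negative $h$.
\end{proof}

\section{Singular points at infinity}\label{sec_sing}

For Sections~\ref{sec_sing}--\ref{sec_deg} we assume that {\em $M$ has higher rank and is not a product}.

Call $p$ {\em elliptic} if $T_pM$ has a complex structure whose complex lines are exactly the null planes. At such a point every Jacobi operator has rank $2$.

\begin{prop}\label{prop_dich}
If $\dim\Phi_p\geq2$, then $p$ is elliptic and $\Phi_p$ consists of the real parts of the $(2,0)$-forms.
\end{prop}

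\begin{proof}
Choose a two-dimensional subspace $\Phi\subset\Phi_p$. We will use the following observation. If $\Phi$ vanishes on only one plane containing $v$, then $v$ has rank $2$. By Proposition~\ref{prop_flat}, that plane is then tangent to a flat. We distinguish four cases according to the quadratic form $\ph\mapsto\ph\wedge\ph$ on $\Phi$.

\smallskip\noindent{\em Case 1: the form vanishes.}
Then $\Phi$ is spanned by $\alpha_1\wedge\alpha_2$ and $\alpha_1\wedge\alpha_3$, where the $\alpha_i$ are independent. Let $e$ span their common kernel. If $\alpha_1(v)\neq0$, then $v$ and $e$ span a flat. Hence $P(\ga_e)$ is dense, so $M=P(\ga_e)$ splits. This is a contradiction.

\smallskip\noindent{\em Case 2: the form is indefinite.}
Then $T_pM=D_1\oplus D_2$, and $\Phi$ is spanned by area forms of the two planes $D_i$. Neither plane is null. Any non-zero vectors $v_1\in D_1$ and $v_2\in D_2$ span a flat. The kernel of the Jacobi operator of $v_2$ lies in $D_1+\R v_2$, so
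\[P(\ga_{v_2})=\exp_p(D_1+\R v_2).\]
Intersecting two such sets shows that $S=\exp_pD_1$ is totally geodesic.

The $\R$-coordinate of $P(\ga_{v_2})=\R\times Y$ is an affine function on the non-flat surface $S$, so it is constant there. Thus $P(\ga_{v_2})=\R\times S\subset P(S)$. These sets cover $M$. Hence $M=P(S)$ splits, again a contradiction.

\smallskip\noindent{\em Case 3: the form has rank one.}
Then $\Phi$ is spanned by $\alpha_1\wedge\alpha_2$ and $\ph=\alpha_1\wedge\alpha_3+\alpha_2\wedge\alpha_4$ for a basis $(\alpha_i)$. Set $D=\ker\alpha_1\cap\ker\alpha_2$. For $0\neq u\in D$ let $W_u=\ker\ph(u,\cdot)$. These are all the hyperplanes containing $D$.

Every $v\in W_u\setminus D$ spans a flat with $u$. So the Jacobi operator of $u$ has kernel $W_u$, and $P(\ga_u)=\exp_pW_u$ is totally geodesic. Now fix $0\neq u'\in D$. Its Jacobi operator vanishes on $D$ and preserves every $W_u$. It therefore preserves every line in $D^\perp$ and acts on $D^\perp$ as a scalar. This is impossible, because its kernel is a hyperplane.

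\smallskip\noindent{\em Case 4: the form is definite.}
Then $\Phi$ is spanned by the real and imaginary parts of a complex $2$-form $\Th$ with $\Th\wedge\Th=0$ and $\Th\wedge\bTh\neq0$. This is a $(2,0)$-form for a complex structure, and the planes annihilated by $\Phi$ are the complex lines. Every vector lies in a null plane, so all complex lines are null. A real $2$-form which vanishes on all complex lines belongs to $\Phi$. Hence $\Phi_p=\Phi$.
\end{proof}

At a point which is not elliptic, every Jacobi operator therefore has rank at most $1$. In particular, the set $E$ of elliptic points is open.

\section{The regular case}\label{sec_ell}

The aim of this section is to prove the following.

\begin{prop}\label{prop_ell}
There are no elliptic points.
\end{prop}

\subsection{Structure equations}
On $E$ the null planes depend smoothly on the direction. So locally they are the complex lines of a smooth almost complex structure. Let $e_1,e_2$ be a frame of type $(1,0)$, with dual coframe $\th^1,\th^2$, and put $\Th=\th^1\wedge\th^2$. Capital indices run over $1,2,\bar1,\bar2$, and repeated indices are summed. We write
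\[\nabla e_A=\omega_A^Be_B,\qquad Re_A=\Omega_A^Be_B,\qquad \Omega_A^B=d\omega_A^B-\omega_A^C\wedge\omega_C^B.\]
Small indices are lowered with the skew symbol $\eps$, where $\eps_{12}=1$, by the rule $X_j=\eps_{ij}X^i$. Thus
\begin{equation}\label{eq_rules}
X^iY_i=-X_iY^i,\qquad\th^i\wedge\th_j=-\delta^i_j\Th,\qquad\th_i\wedge\th_j=\eps_{ij}\Th.
\end{equation}
We omit the bars on indices of conjugate type when no confusion can arise.

By Proposition~\ref{prop_dich},
\begin{equation}\label{eq_K}
K=\kappa\big(3|\Th|^2+2\Re(c\,\Th^2)\big),\qquad\kappa>0,\quad|c|<\tfrac32.
\end{equation}
Hence $\<Re_A,e_B\>=\kappa\Lambda_{AB}$, where
\[\Lambda_{ij}=\eps_{ij}(c\Th+\bTh),\qquad\Lambda_{i\bar j}=\tfrac12\th_i\wedge\bth_j,\]
and the other components follow by conjugation and skew symmetry. Indeed, this tensor has the symmetries of a curvature tensor and reproduces \eqref{eq_K}. Put
\[G=\kappa g^{-1},\qquad q^{ij}=G^{ij},\qquad h^{ij}=G^{i\bar j}.\]
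Then $q$ is symmetric, $h$ is positive Hermitian, and $\Omega_A^B=\Lambda_{AC}G^{CB}$.

Since $M$ has higher rank, the complex line spanned by the velocity of a geodesic is parallel along it. For a real vector $u$ with components $U^i=\th^i(u)$, this means that $\bar U^i\omega_{\bar i}^j(u)$ is a multiple of $U^j$. Separating the terms by their degrees in $U$ and $\bar U$, we obtain
\[\omega_{\bar i}^j=b_i\th^j+\nu^j\bth_i\]
for suitable functions $b_i$ and $\nu^j$. We write $n^j=\overline{\nu^j}$, and we introduce the $1$-forms $\nu=\nu_i\th^i$ and $\bar\nu=n_i\bth^i$.

To remove $b$, let $\psi$ be the real $1$-form with $\psi_{\bar i}=b_i$ and set
\[\nabla'_XY=\nabla_XY-\psi(X)Y-\psi(Y)X.\]
This connection is torsion-free. Its off-diagonal connection forms are
\[\omega'^{\,j}_{\bar i}=\nu^j\bth_i,\qquad\omega'^{\,\bar j}_i=n^j\th_i,\]
and its curvature is
\begin{equation}\label{eq_Om}
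\Omega'^{\,B}_A=\Omega_A^B-\delta_A^B\,d\psi-\rho_A\wedge\th^B,\qquad\rho_A:=\nabla\psi_A+\psi_A\psi=\nabla'\psi_A-\psi_A\psi.
\end{equation}

Let $D$ be the covariant exterior derivative defined by the diagonal blocks of $\omega'$, and let $\tau=\omega'^{\,i}_i$. For a quantity of {\em weight} $(k,l)$ we add the term $k\tau+l\bar\tau$ to $D$. The symbol $\eps$ has weight $(1,0)$ on unbarred indices, so that $D\eps=0$. The weights of $n^j$ and $c$ are $(-1,0)$ and $(-1,1)$, and $\kappa,q,h$ have weight $(-1,-1)$. With these weights all formulas below hold in every frame. On functions we split $D=\partial+\db$ by type.

The absence of torsion gives
\begin{equation}\label{eq_tor}
D\th^j=-2\nu^j\bTh,\qquad D\Th=-2\nu\wedge\bTh.
\end{equation}

By the two Bianchi identities, $d^{\nabla'}(\kappa\Lambda)=2\psi\wedge\kappa\Lambda$. Set $s=D\kappa/\kappa-2\psi$. The parts of type $(2,1)$ of the components $i\bar j$ and $12$ of this identity read
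\begin{align*}
\tfrac12s^{1,0}\wedge\th_i\wedge\bth_j&=-c\nu_i\,\bth_j\wedge\Th,\\
(\db c-2\bar\nu+cs^{0,1})\wedge\Th&=\bar\nu\wedge\Th.
\end{align*}
Therefore
\begin{equation}\label{eq_s}
s=2c\nu+2\bar c\bar\nu,\qquad\db c=(3-2|c|^2)\bar\nu.
\end{equation}

Let $V^A=G^{AB}\psi_B$. From $\nabla g=0$ and \eqref{eq_Om} we get
\begin{equation}\label{eq_GV}
\begin{aligned}
\nabla'G^{AB}&=sG^{AB}-V^A\th^B-V^B\th^A,\\
\nabla'V^A&=sV^A-G(\psi,\psi)\th^A+G^{AB}\rho_B.
\end{aligned}
\end{equation}
In components, the first equation says
\begin{equation}\label{eq_qh}
\begin{aligned}
Dq^{ij}&=sq^{ij}-V^i\th^j-V^j\th^i-(\nu^ih^{jl}+\nu^jh^{il})\bth_l,\\
Dh^{ij}&=sh^{ij}-V^i\bth^j-\bar V^j\th^i-\nu^i\bar q^{jl}\bth_l-n^jq^{il}\th_l.
\end{aligned}
\end{equation}

\begin{lem}\label{lem_first}
There is a function $f$ of weight $(-1,0)$ such that
\begin{align*}
\rho_i&=f\th_i+(\eps_{ik}h^{kj}+2\nu_in^j)\bth_j,\\
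Dn^j&=f\bth^j-\tfrac12\bar q^{jk}\bth_k-ch^{kj}\th_k.
\end{align*}
\end{lem}

\begin{proof}
We have $\Omega'^{\,\bar j}_i=D(n^j\th_i)$. So \eqref{eq_Om} and \eqref{eq_tor} give
\[Dn^j\wedge\th_i-2\nu_in^j\bTh=\eps_{ik}h^{kj}(c\Th+\bTh)+\tfrac12\bar q^{jk}\th_i\wedge\bth_k-\rho_i\wedge\bth^j.\]
By \eqref{eq_rules}, the $(2,0)$-part determines $\partial n^j$ and the $(0,2)$-part determines $\rho_i^{0,1}$, as stated. The $(1,1)$-part is
\[\rho_i^{1,0}\wedge\bth^j=\th_i\wedge(\db n^j+\tfrac12\bar q^{jk}\bth_k).\]
It holds for all $i,j$, so both sides equal $f\th_i\wedge\bth^j$ for a single function $f$.
\end{proof}

Conjugation gives
\begin{equation}\label{eq_nu}
D\nu^j=\bar f\th^j-\tfrac12q^{jk}\th_k-\bar ch^{jk}\bth_k.
\end{equation}

\subsection{Integrability conditions}
Put $W^i=h^{ij}n_j$ and $Z^j=\bar q^{jk}n_k$, and write $\partial c=c_k\th^k$. Note that $\bar W^j=h^{kj}\nu_k$.

\begin{lem}\label{lem_second}
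The following identities hold.
\begin{enumerate}
\item[(a)] $3V^i=4\bar cW^i-6f\nu^i$.
\item[(b)] $c_kh^{kj}=(6f-4c\bar f)n^j+\frac23c^2\bar W^j$.
\item[(c)] $\db f=2\bar f\bar\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Differentiating $\rho_A=\nabla'\psi_A-\psi_A\psi$ and using \eqref{eq_Om}, we find
\[d^{\nabla'}\rho_A=-\Omega_A^C\psi_C=-\Lambda_{AC}V^C.\]
We take $A=i$ and compare the coefficients of $\bTh$. On the right we get $-\eps_{ik}V^k$. The left side is $D\rho_i-n^j\th_i\wedge\rho_{\bar j}$, and its second term does not contribute. By \eqref{eq_tor}, \eqref{eq_qh}, \eqref{eq_nu} and Lemma~\ref{lem_first}, the three summands $f\th_i$, $\eps_{ik}h^{kj}\bth_j$ and $2\nu_in^j\bth_j$ of $\rho_i$ contribute
\[-2f\nu_i,\qquad\eps_{ik}(2V^k-2\bar cW^k),\qquad-2\bar c\,\eps_{ik}W^k-4f\nu_i.\]
Since $\nu_i=-\eps_{ik}\nu^k$, this is (a).

(b) and (c). Let $\Psi_i^k$ be the curvature of the diagonal block of $\omega'$. It differs from $\Omega'^{\,k}_i$ by a form of type $(1,1)$. The form $d\psi=\rho_A\wedge\th^A$ has $(2,0)$-part $2f\Th$. So \eqref{eq_Om} gives
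\[(\Psi_i^k)^{2,0}=(c\,\eps_{il}q^{lk}-3f\delta_i^k)\Th,\qquad(\Psi_i^k)^{0,2}=(\eps_{il}q^{lk}-2\bar f\delta_i^k)\bTh.\]
The Ricci identity $D^2n^j=n^l\bar\Psi_l^j-n^j\Psi_i^i$ now yields
\[(D^2n^j)^{2,0}=(Z^j+4fn^j)\Th,\qquad(D^2n^j)^{0,2}=(\bar cZ^j+\bar fn^j)\bTh.\]
On the other hand, we can differentiate the formula for $Dn^j$ in Lemma~\ref{lem_first}, using \eqref{eq_tor} and \eqref{eq_qh}. Term by term, we obtain
\begin{align*}
(D^2n^j)^{2,0}&=\big(-2fn^j+Z^j+[c_kh^{kj}+2c^2\bar W^j-2c\bar V^j]\big)\Th,\\
(D^2n^j)^{0,2}&=\db f\wedge\bth^j+\big([\bar cZ^j-\tfrac32\bar V^j]+2c\bar W^j\big)\bTh.
\end{align*}
We compare the two results and substitute $\bar V^j=\frac43c\bar W^j-2\bar fn^j$ from (a). This gives (b), and also $\db f\wedge\bth^j=-2\bar fn^j\bTh$, which is (c).
\end{proof}

At any given point we can choose the frame so that $h$ is the identity matrix and $(\nu^1,\nu^2)=(x,0)$ with $x\geq0$. We call such a frame {\em adapted}. The number $x^2=h^{ij}\nu_in_j/\det h$ is independent of the frame and is continuous on $E$. In an adapted frame,
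\[W=(0,x),\qquad V=(-2fx,\tfrac43\bar cx),\qquad\bar\nu=-x\bth_1,\]
and Lemma~\ref{lem_second}(b) becomes
\begin{equation}\label{eq_dc}
\partial c=\tfrac23c^2\nu+(6f-4c\bar f)x\,\th^1.
\end{equation}

\begin{lem}\label{lem_alg}
In every adapted frame, $2x^2=1$ and $3q^{11}=2c$.
\end{lem}

\begin{proof}
We apply $\db$ to Lemma~\ref{lem_second}(a). By \eqref{eq_GV}, \eqref{eq_qh} and Lemma~\ref{lem_first},
\begin{align*}
\db V^i&=2\bar cV^i\bar\nu+\big(q^{ik}\eps_{kl}h^{lj}+2q^{ik}\nu_kn^j+\bar fh^{ij}-\nu^i\bar V^j\big)\bth_j,\\
\db W^i&=(2\bar cW^i-V^i)\bar\nu+\big(fh^{ij}-\nu^iZ^j-\tfrac12h^{ik}\eps_{lk}\bar q^{lj}\big)\bth_j.
\end{align*}
We evaluate in an adapted frame, where $\bth^1=\bth_2$. Using also \eqref{eq_nu}, \eqref{eq_dc} and Lemma~\ref{lem_second}(c), we find the following coefficients.
\[
\begin{array}{c|c|c}
 & i=1,\ \text{coefficient of }\bth_2 & i=2,\ \text{coefficient of }\bth_1\\[2pt]\hline
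\db V^i & q^{11}-\frac43cx^2 & -(1-2x^2)q^{22}-\frac83\bar c^2x^2\\[3pt]
\db(\bar cW^i) & \frac12\bar c(1-2x^2)\bar q^{22} & -\frac43\bar c^2x^2-\frac12\bar c\bar q^{11}\\[3pt]
\db(f\nu^i) & 0 & 0
\end{array}
\]
Hence
\begin{equation}\label{eq_two}
\begin{aligned}
3q^{11}-4cx^2&=2\bar c(1-2x^2)\bar q^{22},\\
9(1-2x^2)q^{22}&=2\bar c(3\bar q^{11}-4\bar cx^2).
\end{aligned}
\end{equation}
Since $|c|<\frac32$, these equations imply $(1-2x^2)q^{22}=0$.

Suppose that the open set where $x\neq0$ and $2x^2\neq1$ is non-empty. On this set $q^{ij}\nu_i\nu_j$ vanishes identically. Differentiating with \eqref{eq_qh} and evaluating in an adapted frame gives
\[\tfrac83\bar cx^2\nu+2xq^{12}D\nu^2=0.\]
By \eqref{eq_nu}, the $(0,1)$-part says $\bar cq^{12}=0$. At a point with $c\neq0$ we would get $q^{12}=0$ and then $\nu=0$, which is absurd. So $c$ vanishes on the whole set. But then \eqref{eq_s} gives $\nu=0$, a contradiction.

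Next suppose that $\nu=0$ on a non-empty open set. The $(0,1)$-part of $Dn^j=0$ has trace $2f$, so $f=0$ there. Lemma~\ref{lem_second}(a) gives $V=0$, hence $\psi=0$ and $\rho=0$. Now Lemma~\ref{lem_first} gives $h=0$, which is impossible.

Thus $2x^2=1$ on a dense subset of $E$, and so everywhere on $E$. The second claim follows from \eqref{eq_two}.
\end{proof}

\subsection{Blow-up along a geodesic}

\begin{proof}[Proof of Proposition~\ref{prop_ell}]
Let $\ga$ be a geodesic in $E$ with velocity $u$ and components $U^i$. Along $\ga$ put
\[\beta=\psi(u),\qquad z=\nu(u),\qquad H=h^{ij}U_i\bar U_j,\qquad Q=q^{ij}U_iU_j,\]
and
\[y=cz,\qquad Y=\Re y,\qquad k=H-2|z|^2.\]
The functions $\beta,H,y,k$ do not depend on the frame. We have $D_uU^i=-2\beta U^i$ and $s(u)=4Y$. So \eqref{eq_qh}, \eqref{eq_nu} and Lemma~\ref{lem_first} give
\begin{equation}\label{eq_ode}
\begin{aligned}
\dot H&=(4Y-4\beta)H+2\Re(z\bar Q),\\
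D_uz&=-2\beta z+\tfrac12Q+\bar cH,\\
\dot\beta&=2k-\beta^2.
\end{aligned}
\end{equation}
The first two equations imply $\dot k=-4\beta k$.

By Lemma~\ref{lem_alg}, $k=|U^1|^2$ in an adapted frame. We choose the initial direction of $\ga$ with $U^1=0$. Then $k=0$ as long as $\ga$ stays in $E$. Hence $H=2|z|^2$, and Lemma~\ref{lem_alg}, \eqref{eq_s} and \eqref{eq_dc} give
\[Q=\tfrac43cz^2,\qquad D_uc=\tfrac23c^2z+(3-2|c|^2)\bar z.\]
Let $\delta=\frac94-|c|^2$ and $m=\delta H>0$. Substituting in \eqref{eq_ode}, we obtain
\[\dot H=(\tfrac{16}3Y-4\beta)H,\qquad\dot\delta=-\tfrac83Y\delta,\qquad\dot y=-2\beta y+\tfrac43y^2+\tfrac32H.\]
Since $|y|^2=\frac12|c|^2H$, the last equation gives
\[\dot Y=-2\beta Y+\tfrac83Y^2+\tfrac23m.\]
So the function $a=\frac23Y-\beta$ satisfies
\begin{equation}\label{eq_ric}
\dot m=4am,\qquad\dot a=a^2+\tfrac43Y^2+\tfrac49m>a^2.
\end{equation}

Reversing $\ga$ if necessary, we may assume $a(0)\geq0$. Then $m$ is non-decreasing for $t\geq0$. By \eqref{eq_K}, the product of the two non-zero eigenvalues of the Jacobi operator of $u$ equals
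\[\delta\,(H^2-|Q|^2)=\tfrac49m^2.\]
If $\ga$ left $E$ at a first positive time, then its Jacobi operator would still have rank $2$ at that time. By Proposition~\ref{prop_dich} this is impossible. Thus $a$ is defined on $[0,\infty)$. But a solution of $\dot a>a^2$ with $a(0)\geq0$ blows up in finite time.
\end{proof}

\section{Curvature given by a single form}\label{sec_deg}

By Propositions~\ref{prop_dich} and \ref{prop_ell}, at every point we have $K=\ph^2$ for a $2$-form $\ph$. It is unique up to sign, and locally smooth where it is non-zero. The full curvature tensor is
\begin{equation}\label{eq_Rphi}
3\<R(x,y)z,w\>=2\ph(x,y)\ph(z,w)+\ph(x,z)\ph(y,w)-\ph(x,w)\ph(y,z).
\end{equation}

\subsection{The form is decomposable}

\begin{lem}\label{lem_dec}
We have $\ph\wedge\ph=0$ everywhere.
\end{lem}

\begin{proof}
We work on the open set where $\ph$ is non-degenerate, and write $\ph_u=\nabla_u\ph$. Take the second Bianchi identity, cyclic in $u,v,w$, and evaluate it on $(v,w)$:
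\begin{multline}\label{eq_bi}
\ph(v,w)\big[2\ph_u(v,w)+\ph_v(w,u)+\ph_w(u,v)\big]\\
+\ph(w,u)\ph_v(v,w)+\ph(u,v)\ph_w(v,w)=0.
\end{multline}
If $v,w$ are independent and $\ph(v,w)=0$, then varying $u$ shows $\ph_v(v,w)=0$. Hence the polynomial $\ph_v(v,w)$ is divisible by $\ph(v,w)$. That is, $\ph_v(v,w)=2a(v)\ph(v,w)$ for a $1$-form $a$. Dividing \eqref{eq_bi} by $\ph(v,w)$ gives
\[\ph_u(v,w)+d\ph(u,v,w)+2a(v)\ph(w,u)+2a(w)\ph(u,v)=0.\]
The cyclic sum of this equation is $d\ph=-a\wedge\ph$. Therefore
\begin{equation}\label{eq_cod}
\ph_u(v,w)=a(u)\ph(v,w)+a(v)\ph(u,w)+a(w)\ph(v,u).
\end{equation}
In particular, $\nabla_v(\ph\wedge\ph)=3a(v)\,\ph\wedge\ph$.

Given $v\neq0$, choose $w,z$ in the kernel of $\ph(v,\cdot)$ with $\ph(w,z)=1$. By \eqref{eq_cod},
\[(\nabla^2_{v,w}\ph)(v,z)=(\nabla_va)(v)+a(v)^2,\qquad(\nabla^2_{w,v}\ph)(v,z)=2a(v)^2.\]
By the Ricci identity and \eqref{eq_Rphi}, the difference of these expressions is
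\[-\ph(R(v,w)v,z)-\ph(v,R(v,w)z)=\tfrac13|\ph(v,\cdot)|^2>0.\]
So along any geodesic, the function $a=a(\dot\ga)$ satisfies $\dot a>a^2$.

Orient the geodesic so that $a(0)\geq0$. Then $|\ph\wedge\ph|$ is non-decreasing, so the geodesic stays in our open set for all $t\geq0$. This contradicts the blow-up of $a$.
\end{proof}

\subsection{Leaves}
Call a point {\em curved} if $\ph\neq0$ there. Such points exist, since $M$ is not flat. At a curved point $p$ the nullity $N_p=\ker\ph$ has dimension $2$, and a plane is null if and only if it meets $N_p$ non-trivially. By \cite{Ma}, the curved points are partitioned into $2$-flats $L_p=\exp_pN_p$. We call these flats {\em leaves}.

\begin{lem}\label{lem_cover}
Every geodesic $\ga$ through a curved point $p$ lies in a $2$-flat. Consequently:
\begin{enumerate}
\item for each leaf $L$, the sets $P(\ell)$ with $\ell\subset L$ a line cover $M$;
\item any two leaves contain a pair of parallel lines.
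\end{enumerate}
\end{lem}

\begin{proof}
We may assume $\ga\not\subset L_p$, so that $\ga$ has rank at most $3$. If $\ga$ is a limit of geodesics of rank $2$, then it lies in a flat by Proposition~\ref{prop_flat}.

Otherwise the rank is $3$ near $\ga$. By Lemma~\ref{lem_int}, $p$ is then an interior point, relative to $L_p$, of the closed convex set $C=P(\ga)\cap L_p$. We claim that $C$ contains a line. This is clear if $C=L_p$. If not, let $\ga'$ be the parallel of $\ga$ through a boundary point of $C$. It has rank at most $3$, and by Lemma~\ref{lem_int} it is a limit of geodesics of rank $2$. So it lies in a flat. This flat is contained in $P(\ga)$, and its tangent plane meets the nullity, so it contains a line of $L_p$. This proves the claim.

By convexity, $C$ contains a line through $p$. This line spans a flat with $\ga$ inside $P(\ga)$.

Every flat through $p$ contains a line of $L_p$, which gives (1). A flat through points of two different leaves contains a line of each. These lines are disjoint and hence parallel, which gives (2).
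\end{proof}

By \eqref{eq_par}, non-parallel lines $\ell,\ell'$ in a leaf $L$ satisfy $P(\ell)\cap P(\ell')=P(L)$.

\begin{lem}\label{lem_sep}
For such lines, every segment from $P(\ell)$ to $P(\ell')$ meets $P(L)$.
\end{lem}

\begin{proof}
We first show that if $\ell_0\subset L$ is a line with $P(\ell_0)\neq P(L)$, then $P(\ell_0)$ has dimension $4$. Suppose that it has dimension $3$, and let $p\in P(\ell_0)\setminus P(L)$ be curved. By Lemma~\ref{lem_cover}, $L_p$ contains a line parallel to a line of $L$. Since $p\notin P(L)$, this line is parallel to $\ell_0$. So $L_p\subset P(\ell_0)$, and every plane tangent to $P(\ell_0)$ at $p$ is null.

The remaining set $P(L)$ is either $L$ itself or the product of $L$ with an interval. It follows that $P(\ell_0)$ is flat. A convex subset of $\R^3$ which contains a plane is a union of parallel planes. Hence $P(\ell_0)=P(L)$, a contradiction.

The sets $P(\ell_0)\setminus P(L)$ are disjoint for different directions of $\ell_0$, and the non-empty ones have interior points. So only countably many of them are non-empty. A segment from $P(\ell)$ to $P(\ell')$ which avoids $P(L)$ would thus be partitioned into countably many closed sets, at least two of them non-empty. By Sierpi\'nski's theorem, this is impossible.
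\end{proof}

\begin{prop}\label{prop_helly}
There is a line $\ell$ such that every leaf contains a parallel of $\ell$.
\end{prop}

\begin{proof}
Suppose not. Choose non-parallel leaves $L_1,L_2$, and let $\ell_{12}$ be a line which has parallels in both. It is unique up to parallelism. Choose a leaf $L_3$ which contains no parallel of $\ell_{12}$, and define $\ell_{13}$ and $\ell_{23}$ accordingly. The three leaves are pairwise non-parallel, and so are the three lines.

\smallskip\noindent{\em Claim: some $3$-flat $F$ satisfies $P(L_i)\cap P(L_j)=P(F)$ for all $i\neq j$.}

Consider a flat strip bounded by parallels of $\ell_{23}$ in $L_2$ and in $L_3$. Since $L_2\subset P(\ell_{12})$ and $L_3\subset P(\ell_{13})$, every segment across the strip meets $P(L_1)$, by Lemma~\ref{lem_sep}. By convexity, $P(L_1)=L_1\times Y$ contains a parallel of $\ell_{23}$. This line is not parallel to a line in $L_1$, so it projects onto a line in $Y$.

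Let $F$ be the product of $L_1$ with this projection. The directions of the three lines $\ell_{ij}$ span $F$. By \eqref{eq_par}, both $P(F)$ and $P(L_i)\cap P(L_j)$ equal $P(\ell_{12})\cap P(\ell_{13})\cap P(\ell_{23})$. This proves the claim.

\smallskip
The set $P(F)$ is the product of $F$ with an interval, possibly a point. Its interior is flat and so contains no curved point. The complement of this interior is covered by at most two closed half-spaces, each bounded by a $3$-flat parallel to $F$. Two of our leaves, say $L_i$ and $L_j$, lie in the same half-space. Denote its boundary by $F'$.

Each of the two leaves has constant distance from $F'$. They cannot both lie in $F'$, because non-parallel planes in $\R^3$ intersect. Say $L_j\not\subset F'$. The convex set $P(L_j)$ contains $F'$ and a point beyond $F'$. So it has dimension $4$, and it contains an initial piece of every geodesic which enters the half-space orthogonally to $F'$.

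If $L_i\not\subset F'$, then the same holds for $P(L_i)$, and this contradicts the claim. If $L_i\subset F'$, then $L_i$ lies in the four-dimensional product $P(L_j)$. The directions parallel to $L_j$ then belong to the nullity along $L_i$. So $L_i$ is parallel to $L_j$, which is again a contradiction.
\end{proof}

\section{Proof of the main result and its application}\label{sec_main}

\begin{proof}[Proof of Theorem~\ref{thm_A}]
Suppose that $M$ is not a product, and let $\ell$ be the line from Proposition~\ref{prop_helly}. Every curved point lies in $P(\ell)$, and there the direction of $\ell$ belongs to the nullity.

Fix $p\in\ell$. Extend a unit tangent vector of $\ell$ at $p$ to a smooth vector field $U$ on $M$, by parallel transport along the rays from $p$. On $P(\ell)$ the field $U$ is the direction of $\ell$, and outside $P(\ell)$ the curvature vanishes. Hence $R(\cdot,\cdot)U=0$ everywhere.

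Let $\ga$ be a ray from $p$ and $J$ a Jacobi field along it with $J(0)=0$. Then
\[\nabla_{\dot\ga}\nabla_JU=R(\dot\ga,J)U=0,\]
and $\nabla_JU$ vanishes at $p$. So $U$ is parallel, and $M$ splits off a line. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_B}]
Theorem~\ref{thm_A} says that (1) implies (4). The Tits diameter equals $\pi$ if and only if every geodesic bounds a flat half-plane \cite[Section~4]{BGS}. So (4) implies (2), and (2) implies (1).

In a non-trivial product, the ideal boundary of a factor is a non-empty proper closed symmetric set. So (4) implies (3). Finally, if (3) holds, then the holonomy group is not transitive on the unit sphere \cite{Eb}. By Berger's theorem, $M$ is a product or a symmetric space of higher rank, and (1) follows.
\end{proof}

\end{document}
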